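\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,parskip,times}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}

\title{$\mathrm{polylog}(h)$ Steiner Point Removal in $K_h$-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner point removal (SPR) problem asks for a weighted minor of a graph whose vertices are a given set of terminals and whose metric approximates the original distances between them. Hershkowitz and Li achieved constant distortion for $K_4$-minor-free graphs. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than extended this to $K_h$-minor-free graphs, with distortion $2^{O(h\log h)}$. The best lower bound is $\Omega(\sqrt{\log h})$.

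We prove that distortion $(\log h)^{O(1)}$ is achievable, independently of the number of vertices and terminals. This is optimal up to the value of the exponent. Our main tool is a \emph{linked hierarchy}: a nested family of vertex sets with small boundaries, in which two short walks that start together must leave each set close to one another.
\end{abstract}

\section{Introduction}

A large graph often matters only through the distances among a few of its vertices, and one would then like to discard the rest. If the graph is planar, or has small treewidth, one would also like to keep that property, since algorithms depend on it. Passing to a minor preserves every minor-closed property at once.

This is the setting of Steiner point removal (SPR). The input is a graph $G=(V,E,w)$ with positive edge weights and a set of terminals $V'\subseteq V$. An \emph{$\alpha$-SPR solution} is a weighted graph $G'=(V',E',w')$ such that
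\begin{enumerate}
\item $G'$ is a minor of $G$;
\item $d_G(u,v)\le d_{G'}(u,v)\le \alpha\cdot d_G(u,v)$ for all $u,v\in V'$.
\end{enumerate}
The number $\alpha$ is the \emph{distortion}.

Gupta \cite{Gup} obtained distortion $8$ for trees, which Chan, Xia, Konjevod and Richa \cite{CXKR} proved optimal. Basu and Gupta \cite{BG} obtained constant distortion for outerplanar graphs, and Hershkowitz and Li \cite{HL} did so for series-parallel ($K_4$-minor-free) graphs. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than \cite{CCL} then handled all $K_h$-minor-free graphs, with distortion $2^{O(h\log h)}$.

Some dependence on $h$ is necessary. Improving a bound of Chen and Tan \cite{CT}, Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ} gave arbitrarily large $n$-vertex instances that need distortion $\Omega(\sqrt{\log n})$. Such an instance excludes $K_{n+1}$. Thus the lower bound in terms of $h$ is $\Omega(\sqrt{\log h})$, two exponentials below the upper bound.

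\subsection{Our Contributions}

We show that the correct dependence on $h$ is polylogarithmic.

\begin{theorem}\label{thm:spr}
There is an absolute constant $C$ such that for every $h\ge3$, every $K_h$-minor-free graph $G=(V,E,w)$ with terminals $V'\subseteq V$ has a weighted minor $G'=(V',E',w')$ satisfying
\[
d_G(u,v)\le d_{G'}(u,v)\le O(\log^C h)\cdot d_G(u,v)\qquad\text{for all }u,v\in V'.
\]
For each fixed $h$, such a minor can be found in deterministic polynomial time.
\end{theorem}

The case $h=4$ is the theorem of \cite{HL}. Graphs of treewidth $t$ exclude $K_{t+2}$, so they admit distortion $(\log t)^{O(1)}$. By the lower bound above, only the exponent in Theorem~\ref{thm:spr} can be substantially improved. Our $C$ is large, and we do not determine the optimal exponent.

Two parts of the proof may be useful elsewhere. The first is a bootstrapping argument. It shows that we need only save a fixed power in the number of hops on a short path, at a polylogarithmic cost in cluster diameter. The second is a way to assign each vertex a nearby node of a tree decomposition, so that only $O(\log k)$ nodes are used in any ball when the separators have size $k$ (Lemma~\ref{lem:checkpoint}). This bound does not involve the depth of the tree, which is why our distortion does not depend on $|V|$ or $|V'|$.

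\section{Related Work}

\subsection{SPR and Related Problems}

For general graphs, Kamma, Krauthgamer and Nguyen \cite{KKN} obtained distortion polylogarithmic in $|V'|$. Cheung \cite{Che} improved this to $O(\log^2|V'|)$ and Filtser \cite{Fil18} to $O(\log|V'|)$. Filtser \cite{Fil20} also reduced SPR to scattering partitions, and \cite{HL} uses this reduction. Chang et al.\ \cite{CCL} showed that a weaker object, the shortcut partition, is enough. Theirs is the closest work to ours, and we follow their plan of going through such a partition. Our construction of the partition is different.

If a random minor is allowed and distances need only be preserved in expectation, then distortion $O(\log h\log\log h)$ follows from the results of Englert et al.\ \cite{EGK} and Conroy and Filtser \cite{CF}. That guarantee does not give one minor that is good for all pairs.

\subsection{Decompositions of Minor-Free Graphs}

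Low-diameter decompositions of minor-free graphs go back to Klein, Plotkin and Rao \cite{KPR}. The optimal logarithmic padding was obtained for treewidth in \cite{FFI} and for excluded minors in \cite{CF}.

We use several established ideas. We pass from bounded treewidth to layered treewidth to excluded minors, as Bonamy et al.\ \cite{BBE} do for asymptotic dimension. We group layers into bands as in Baker \cite{Bak}, and we close sets of tree nodes under least common ancestors as in \cite{FLMS}. Lemma~\ref{lem:few} is a version of ball carving in which paths meet few clusters, as in \cite{KKN,Fil20}. The use of binary expansions in Lemma~\ref{lem:checkpoint} is in the spirit of Cole and Vishkin \cite{CV}.

\section{Preliminaries}

\subsection{The Structure of Minor-Free Graphs}

In a tree decomposition, the \emph{adhesion set} of a tree edge is the intersection of its two bags. The \emph{torso} of a node is the graph induced by its bag, with each incident adhesion set made into a clique. A \emph{layering} is an ordered partition of the vertices in which every edge lies in one layer or in two consecutive layers. A graph has \emph{layered treewidth} at most $k$ if it has a layering and a tree decomposition such that each bag has at most $k$ vertices in each layer.

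\begin{definition}[Structured Graph]
A graph is $k$-structured if it has a tree decomposition whose adhesion sets have size at most $k$, and in which each torso has at most $k$ vertices, its \emph{apices}, whose deletion leaves layered treewidth at most $k$.
\end{definition}

\begin{theorem}[\cite{GSW,DMW}]\label{thm:structure}
Every $K_h$-minor-free graph is $h^{O(1)}$-structured.
\end{theorem}

This combines two results; we may assume $h\ge5$. Gorsky, Seweryn and Wiederrecht \cite[Theorem 1.1]{GSW} express every $K_h$-minor-free graph as a clique-sum of graphs of the following kind. After deleting $h^{O(1)}$ vertices, each embeds in a surface in which $K_h$ does not embed, apart from $h^{O(1)}$ vortices of width $h^{O(1)}$. Such a surface has Euler genus $O(h^2)$. Dujmovi\'c, Morin and Wood \cite[Theorem 22 with $a=0$]{DMW} show that a graph embedded in Euler genus $g$ apart from $p$ vortices of width $q$ has layered treewidth at most $(q+1)(2g+2p+3)$. A clique lies in one bag and two layers, so the cliques used in the sums also have size $h^{O(1)}$.

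We also need the classical network decomposition.

\begin{lemma}[\cite{AP,LS}]\label{lem:color}
The vertices of a graph with at most $k$ vertices can be colored with $O(\log 2k)$ colors so that every monochromatic component has diameter $O(\log 2k)$. The coloring can be found in deterministic polynomial time.
\end{lemma}

\subsection{Shortcut Clusterings}

A \emph{clustering} $\Pi$ of a graph $G$ is a partition of its vertices into connected sets. The \emph{quotient} $G/\Pi$ is the unweighted graph obtained by contracting the clusters, and $[v]$ is the cluster of $v$. The following is a relaxation of the shortcut partitions of \cite{CCL}.

\begin{definition}[Shortcut Clustering]
A clustering $\Pi$ of a weighted graph $G$ is an $(\alpha,\Delta)$-shortcut clustering if:
\begin{enumerate}
\item \textbf{Diameter:} $d_G(u,v)\le\Delta$ whenever $[u]=[v]$;
\item \textbf{Few Hops:} if $d_G(u,v)\le\Delta$, then $G/\Pi$ has a walk from $[u]$ to $[v]$ with at most $\alpha$ edges, and every vertex in a cluster of this walk is within distance $2\Delta$ of $u$.
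\end{enumerate}
We call $G$ \emph{$\alpha$-shortcuttable} if it has such a clustering for every $\Delta>0$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Let $\alpha\ge1$. If $G-V'$ is $\alpha$-shortcuttable under every choice of positive weights, then $G$ with terminals $V'$ has an $O(\alpha^2)$-SPR solution.
\end{theorem}

Reductions of this kind are due to \cite{Fil20,CCL}. Since our definition differs from theirs, we give a short proof in Appendix~\ref{app:reduction}.

\section{Intuition and Overview of Techniques}

By Theorem~\ref{thm:reduction}, the distortion bound in Theorem~\ref{thm:spr} follows from the next statement.

\begin{theorem}\label{thm:shortcut}
Every weighted $K_h$-minor-free graph is $(\log h)^{O(1)}$-shortcuttable.
\end{theorem}

\subsection{General Approach}

An $n$-vertex graph is trivially $n$-shortcuttable, and we improve this bound repeatedly. Suppose we can achieve $\ell$ hops. Contract such a clustering at a small scale, so that short paths become walks with at most $\ell$ edges. We contract further until their ends are about $\ell^{1/3}$ hops apart. The new walks may stray by about $\ell^{1/3}$ times the small scale, and we take this as the new scale. At the new scale we have about $\ell^{2/3}$ hops. All other losses are polylogarithmic in $h\ell$, so the process continues until $\ell$ is polylogarithmic in $h$.

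\subsection{Linked Hierarchies}

Ball carving shortens any $N$ walks to $O(\log N)$ hops, but our family of walks can be arbitrarily large. A separator in a tree decomposition, however, has only polynomially many pairs of vertices. We reserve walks between these pairs, and reorganize the decomposition so that different separators reserve disjoint sets. After shortening the reserved walks, any two short walks that meet below a separator cross it within a few hops of each other.

\subsection{Checkpoints and How to Use Them}

It remains to shorten walks that climb through many nodes of the tree. A natural rule is to contract first the walks that climb highest. A blocked walk follows the walk that blocked it, and returns to its own course at a separator. The difficulty is that the blocking walk may itself be blocked by a slightly higher one, and so on indefinitely.

We therefore round the top of each walk to a \emph{checkpoint}, and treat walks with the same checkpoint together. Walks in one chain of blockings run alongside each other, so they use few checkpoints, and the chain is short. Rounding leaves a part of each walk near its top unshortened. A second round deals with that part.

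\section{Notation and Conventions}

\textbf{Quotients:} Distance in an unweighted graph is measured in \emph{hops}. The \emph{image} of a walk in a quotient is its sequence of clusters, with consecutive repetitions removed. Hops between vertices ``in a quotient'' are hops between their images. A bound on hops remains true after further contraction.

\textbf{Systems:} An \emph{$\ell$-system} $(Q,\mcP)$ consists of an unweighted graph $Q$ and a set $\mcP$ of walks with at most $\ell$ edges, called \emph{pieces}. We require that $\mcP$ contain all vertices and edges of $Q$ and be closed under reversal and subwalks. The system \emph{generated} by some walks is the smallest one containing them. An induced subgraph inherits the pieces that lie in it, and a quotient inherits the images of all pieces.

\textbf{Cost:} The \emph{$\mcP$-cost} of a walk is the least number of pieces of which it is a concatenation; a single vertex has cost $0$. Cost is at most the number of edges and does not increase on taking subwalks. Minimum cost defines $\mcP$-distance, $\mcP$-balls and $\mcP$-diameter. For diameter \emph{within} a set, the connecting walks must stay in that set.

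\textbf{Composition:} Suppose a clustering has clusters of diameter at most $D$, and a clustering of the inherited quotient system has clusters of diameter at most $D'$. Then the combined clusters have diameter at most $(D+1)(D'+1)$: lift each piece of a connecting walk, and join consecutive lifts by walks of cost at most $D$.

\textbf{Trees:} In a rooted tree, $y\preceq x$ means that $x$ is an ancestor of $y$ or equals $y$. Then $[y,x]$ is the path from $y$ to $x$, and $(y,x]$ is this path without $y$. Two nodes are \emph{related} if they are comparable under $\preceq$.

\textbf{Asymptotics:} Logarithms are base $2$. Given parameters $k$ and $\ell$, put $\lambda=\log(4k\ell)$ and $\kappa=\lceil\ell^{1/3}\rceil$. We write $\poly$ for $(2k\ell)^{O(1)}$ and $\tO(f)$ for $f\cdot\lambda^{O(1)}$. All hidden constants are absolute.

\section{Contractions and Bootstrapping}

In this section we reduce Theorem~\ref{thm:shortcut} to a statement about systems, and we show how to shorten a small number of pieces.

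\begin{definition}[Contraction]
A $(D,J)$-contraction of a system $(Q,\mcP)$ is a clustering whose clusters have $\mcP$-diameter at most $D$, such that the ends of every piece are within $J$ hops in the quotient.
\end{definition}

\begin{theorem}\label{thm:core}
An $\ell$-system $(Q,\mcP)$ has an $(\tO(1),\tO(\ell^{1/3}))$-contraction if either
\begin{enumerate}
\item[(a)] $Q$ has treewidth less than $k$, or
\item[(b)] every minor of $Q$ is $k$-structured.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{thm:core} in Sections~\ref{sec:hier}--\ref{sec:use}.

\subsection{Bootstrapping}

\begin{proof}[Proof of Theorem~\ref{thm:shortcut} from Theorem~\ref{thm:core}]
Let $G$ be $K_h$-minor-free and $\alpha$-shortcuttable, with $\alpha$ an integer. Let $D,J\ge1$ be integer bounds given by Theorem~\ref{thm:core}(b) for $\ell=\alpha$ and the $k=h^{O(1)}$ of Theorem~\ref{thm:structure}. Put $X=4(J+1)(D+1)$. We show that $G$ is $\alpha'$-shortcuttable for $\alpha'=(X+1)(J+1)$.

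Given $\Delta$, let $\delta=\Delta/X$ and take an $(\alpha,\delta)$-shortcut clustering $\Pi$. For each pair at distance at most $\delta$, fix a walk as in the definition. Let $Q$ be the spanning subgraph of $G/\Pi$ formed by the edges of these walks, and let $\mcP$ be the system they generate. The union of the clusters on any piece has $d_G$-diameter at most $4\delta$.

A $(D,J)$-contraction of $(Q,\mcP)$ gives a coarser clustering of $G$, whose clusters have $d_G$-diameter at most $4\delta D\le\Delta$. If $d_G(x,x')\le\delta$, then the new clusters of $x$ and $x'$ are joined by at most $J$ edges coming from $Q$. All clusters on this walk lie within distance $4\delta D(J+1)+4\delta J\le\Delta$ of $x$.

Now suppose $d_G(u,v)\le\Delta$, and follow a shortest path from $u$ to $v$. From the current vertex $x$, use the walk just found to reach the last vertex $x'$ with $d_G(x,x')\le\delta$. Then cross one more edge of the path, unless $x'=v$. Every step but the last advances by more than $\delta$, so there are at most $X+1$ steps. We obtain a walk with at most $\alpha'$ edges whose clusters lie within $2\Delta$ of $u$.

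Finally, $\alpha'=O(DJ^2)\le\alpha^{2/3}(\log h\alpha)^{O(1)}$. Hence there is $\alpha_0=(\log h)^{O(1)}$ such that $\alpha'\le\alpha/2$ whenever $\alpha\ge\alpha_0$. Singleton clusters show that $G$ is $|V|$-shortcuttable. Starting there and iterating, we reach $\alpha\le\alpha_0$.
\end{proof}

\subsection{Shortening a Few Pieces}

\begin{lemma}\label{lem:few}
Given $N$ pieces of a system, there is a clustering in which each cluster has diameter $O(\log 2N)$ within itself, and the ends of each given piece are within $O(\log 2N)$ hops in the quotient.
\end{lemma}

\begin{proof}
We create clusters one at a time. For each given piece we keep a sequence of consecutively adjacent items leading from one of its ends to the other. An item is either a cluster or a \emph{live segment}, which is a subwalk of the piece made of unclustered vertices. Initially the piece is one live segment. When a new cluster meets a live segment, we \emph{update} the sequence: everything from its first live vertex in the cluster to its last one is replaced by the cluster. A sequence with $s$ live segments that has been updated $t$ times has weight $2^t4^s$. We keep the total weight at most $4N$.

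While a live segment exists, choose a vertex on it. Let $X_\rho$ be the set reachable from this vertex by walks of cost at most $\rho$ through unclustered vertices. Let $\omega_\rho$ be the total weight of the sequences with a live vertex in $X_\rho$. Since $1\le\omega_\rho\le4N$, some $1\le\rho\le O(\log 2N)$ has $\omega_\rho\le\frac{15}{14}\omega_{\rho-1}$. Make $X_\rho$ a cluster. Its diameter within itself is at most $2\rho$.

A sequence counted in $\omega_{\rho-1}$ has an entire live segment inside $X_\rho$. Its number of live segments drops, so it loses at least half its weight. Any other updated sequence gains at most one live segment, so its weight grows by a factor of at most $8$. The total change is at most $-\frac12\omega_{\rho-1}+\frac7{14}\omega_{\rho-1}=0$.

When no live segments remain, make the unclustered vertices singletons. Each sequence was updated at most $\log 4N$ times, and so consists of at most that many clusters.
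\end{proof}

\section{Linked Hierarchies}\label{sec:hier}

\subsection{Hierarchies, Exits and Records}

\begin{definition}[Hierarchy]
A hierarchy of $Q$ is a rooted tree $T$ with a map $\tau:V(Q)\to V(T)$ that sends adjacent vertices to related nodes. For a node $y$, let $V_y=\tau^{-1}(y)$ and $U_y=\{v:\tau(v)\preceq y\}$. Let $S_y$ be the set of vertices outside $U_y$ with a neighbor in $U_y$. The \emph{width} is $\max_y|S_y|$.
\end{definition}

Every $u\in S_y$ has $\tau(u)\succ y$. It follows that a connected vertex set has a \emph{highest node}: a value of $\tau$ on the set that is $\succeq$ all the others. If a walk starts in $U_y$ and leaves it, its \emph{exit} from $U_y$ is its first vertex outside $U_y$. The exit lies in $S_y$.

\begin{definition}[Linked Hierarchy]
Let $H\ge1$. A hierarchy of an $\ell$-system is $H$-linked if the following holds for every node $y$ and every $1\le\rho\le\ell/H$. If a walk of cost at most $\rho$ has its inner vertices in $U_y$ and its ends outside $U_y$, then its ends are within $\rho H$ hops.
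\end{definition}

We use this in the following form, which is obtained by concatenating two prefixes.

\begin{lemma}\label{lem:exit}
In an $H$-linked hierarchy, suppose two walks start at the same vertex of $U_y$ and both leave $U_y$. If their costs sum to at most $\rho\le\ell/H$, then their exits are within $\rho H$ hops.
\end{lemma}

The \emph{records} $p_0,\dots,p_t$ of a walk are defined as follows. The first vertex is $p_0$, and $p_{i+1}$ is the exit of the walk from $U_{\tau(p_i)}$, as long as there is one. Thus $\tau(p_0)\prec\dots\prec\tau(p_t)$.

\begin{definition}[Climbing Walk]
A walk is $\zeta$-climbing if, for each record $p_i$, all vertices from $p_i$ to $p_{i+1}$ inclusive are within $\zeta$ hops of $p_i$. For the last record we require this up to the end of the walk.
\end{definition}

\subsection{Checkpoints}

\begin{lemma}\label{lem:checkpoint}
Let $(Q,\mcW)$ be a system with a hierarchy of width at most $k$. Each vertex $v$ can be given a \emph{checkpoint} $c(v)\succeq\tau(v)$ such that:
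\begin{enumerate}
\item some walk of $\mcW$-cost at most $20$ leads from $v$ to a vertex $u$ with $\tau(u)\succeq c(v)$;
\item $c$ takes $O(\log 2k)$ values on each $\mcW$-ball of radius $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_i(v)$ be the highest node of the ball of radius $2i$ around $v$. This ball is connected, and $\tau(v)=a_0(v)\preceq a_1(v)\preceq\cdots$.

We first give the nodes ranks in $\{1,\dots,k+1\}$, from the root down. For each $u\in S_y$, forbid at $y$ the minimum rank on $(y,a_1(u)]$. Give $y$ any rank that is not forbidden. The ranks have the following property, for every vertex $p$ and every $i\ge0$.
\begin{quote}
$(*)$ If two nodes of $[a_i(p),a_{i+1}(p)]$ have rank $\theta$, then some node of $[a_i(p),a_{i+2}(p)]$ has rank less than $\theta$.
\end{quote}
Indeed, let $y\prec y'$ be the two nodes. The ball of radius $2i$ around $p$ lies in $U_y$. A walk of cost at most $2$ leads from this ball to a vertex mapped to $a_{i+1}(p)\succ y$. Its exit $u$ from $U_y$ satisfies $a_{i+1}(p)\preceq a_1(u)\preceq a_{i+2}(p)$. So $(y,a_1(u)]$ contains $y'$, and its minimum rank is at most $\theta$. That minimum was forbidden at $y$, so it is less than $\theta$.

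Next we define $c$. Let $\theta^-(v)$ be the minimum rank on $[a_1(v),a_{10}(v)]$, and let $\theta^+(v)$ be the minimum rank on $[a_3(v),a_8(v)]$. Let $\theta(v)$ be the integer in $[\theta^-(v),\theta^+(v)]$ divisible by the largest power of two. Let $c(v)$ be a node of $[a_1(v),a_{10}(v)]$ with rank at most $\theta(v)$ that is closest to $a_5(v)$. The first property holds because $c(v)\preceq a_{10}(v)$.

For the second property, let $v$ range over the ball of radius $2$ around $p$. For $i\ge1$ we have $a_{i-1}(p)\preceq a_i(v)\preceq a_{i+1}(p)$. Hence
\[
[a_4(p),a_7(p)]\subseteq[a_3(v),a_8(v)]\subseteq[a_2(p),a_9(p)]\subseteq[a_1(v),a_{10}(v)],
\]
and all these intervals lie on the path from $\tau(p)$ to the root. The minimum rank $\mu$ on $[a_2(p),a_9(p)]$ therefore lies in $[\theta^-(v),\theta^+(v)]$ for every $v$. Let $2^s$ be the largest power of two dividing $\theta(v)$. Then $\theta(v)$ and $\mu$ lie strictly between the same two consecutive multiples of $2^{s+1}$, and $\theta(v)$ is their midpoint. So $s$ and $\mu$ determine $\theta(v)$, and $\theta(v)$ takes at most $1+\log(k+1)$ values.

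Fix one such value $\theta$. No node of $[a_4(p),a_7(p)]$ has rank below $\theta$. By $(*)$, the interval $I=[a_4(p),a_6(p)]$ has at most two nodes of rank at most $\theta$. Also $a_5(v)\in I$. So if $\theta(v)=\theta$, then $c(v)$ is one of those two nodes, or the nearest node of rank at most $\theta$ above $I$ or below $I$ on the root path of $\tau(p)$. This leaves four possibilities.
\end{proof}

\section{Computing Linked Hierarchies}\label{sec:build}

The two cases of Theorem~\ref{thm:core} have the same proof, except in Lemma~\ref{lem:node}, where case (b) invokes case (a) of the theorem. This section and the next should therefore be read first for (a) and then for (b). In each case we may assume that $\ell\ge\lambda^{C'}$ for a sufficiently large constant $C'$, since otherwise singleton clusters prove the theorem.

The goal of this section is the following lemma.

\begin{lemma}\label{lem:build}
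Let $(Q,\mcP)$ be as in Theorem~\ref{thm:core}. There are an $\ell$-system $(Q,\mcP^*)$ whose pieces have $\mcP$-diameter at most $4$, a clustering $\Pi$ whose clusters have $\mcP$-diameter $\tO(1)$, and a hierarchy of $Q/\Pi$, with these properties.
\begin{enumerate}
\item The hierarchy has width $\poly$ and is $\tO(1)$-linked for the image of $\mcP^*$.
\item For each $P\in\mcP$ there is $P^*\in\mcP^*$ with the same ends. In $Q/\Pi$, every vertex of $P^*$ is within $\tO(1)$ hops of $P$. The image of $P^*$ splits into two $\tO(\kappa)$-climbing walks, which start at its two ends and finish at a common position.
\end{enumerate}
\end{lemma}

Throughout the section, $\mcP^+$ is the set of all walks with at most $\ell$ edges that lie in some $\mcP$-ball of radius $2$. It is an $\ell$-system containing $\mcP$, and its pieces have $\mcP$-diameter at most $4$.

\subsection{An Initial Hierarchy with Reserved Walks}

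Fix a tree decomposition of $Q$ witnessing (a) or (b), and root its tree $T_0$. In both cases the adhesion sets have size at most $k$. A \emph{boundary edge} of a subtree is an edge of $T_0$ with exactly one end in it. We build a tree $T$ recursively. Each node $y$ of $T$ corresponds to a subtree $T_y$ of $T_0$ with at most two boundary edges, and the root corresponds to $T_0$.

Let $U^\circ_y$ be the set of vertices that occur only in bags of $T_y$, and let $S^\circ_y$ be its set of outside neighbors. Each vertex of $S^\circ_y$ is in the adhesion set of a boundary edge, so $|S^\circ_y|\le2k$. A \emph{$y$-walk} has its ends in $S^\circ_y$ and its inner vertices in $U^\circ_y$. For each pair of distinct vertices of $S^\circ_y$, reserve the following $y$-walks between them, when they exist:
\begin{itemize}
\item a \emph{bypass}, which has the fewest edges among such walks in $\mcP$;
\item a \emph{tie}, which has minimum $\mcP^+$-cost, provided this cost is at most $\ell$.
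\end{itemize}
Let $L_y$ be the set of inner vertices of these walks. Then $|L_y|=O(k^2\ell^2)$.

In $T_y$, mark the root, the ends of boundary edges, and one node whose bag contains $v$ for each $v\in L_y$. Then mark all least common ancestors of marked nodes. This at most doubles the number of marks, so there are $\poly$ marks. The children of $y$ correspond to the components left after deleting the marked nodes from $T_y$. Each component has one boundary edge going up and at most one going down, and both lead to marked nodes. (Two downward edges would put a least common ancestor of marks inside it.) So the recursion can continue.

Let $\tau^\circ(v)$ be the lowest $y$ with $v\in U^\circ_y$. Adjacent vertices share a bag, and subtrees $T_y$ that intersect are nested. Hence $(T,\tau^\circ)$ is a hierarchy, with sets $U^\circ_y$ and $S^\circ_y$. Its set $V^\circ_y$ consists of the vertices of $U^\circ_y$ that occur in a bag marked for $y$. In particular $L_y\subseteq V^\circ_y$, so the sets $L_y$ are pairwise disjoint.

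\subsection{Rerouting the Pieces}

Given $P\in\mcP$, split it at a vertex mapped to its highest node, and direct both halves toward that vertex. In one half, call a position $p$ an \emph{anchor} if all earlier vertices lie in $U^\circ_{\tau^\circ(p)}$. The first and last positions are anchors.

Let $p,p'$ be consecutive anchors, and let $y=\tau^\circ(p)$. The vertices strictly between them lie in $U^\circ_y\setminus V^\circ_y$. If there are any, they are connected and so lie in $U^\circ_{y'}$ for one child $y'$ of $y$. The subwalk from $p$ to $p'$ is then a $y'$-walk in $\mcP$. Replace it by the bypass with the same ends, or remove it if its ends coincide.

Doing this throughout both halves gives $P^*$. It has at most $\ell$ edges and lies within $\mcP$-distance $2$ of the first vertex of $P$, so $P^*\in\mcP^+$. Let $\mcP^*\subseteq\mcP^+$ be the system generated by all the walks $P^*$.

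Each half of $P^*$ is a sequence of consecutive \emph{blocks} $B_1,B_2,\dots$ with nodes $y_1\prec y_2\prec\cdots$. The block $B_i$ consists of the anchors in $V^\circ_{y_i}$, each followed by the inner vertices of the bypass that starts there, if any. These bypasses belong to children of $y_i$.

\subsection{Contracting and Raising the Reserved Walks}

Write each tie as a concatenation of the minimum number of pieces of $\mcP^+$. For each $y$, collect all subwalks inside $L_y$ of its bypasses and of the pieces of its ties. There are $\poly$ of them. Apply Lemma~\ref{lem:few} to them, in the system they generate on $Q[L_y]$. Leave all vertices outside the sets $L_y$ as singletons, and call the quotient $Q_1$.

In $Q_1$, any two vertices of a bypass are within $O(\lambda)$ hops. Also, the ends of a $y$-walk of $\mcP^+$-cost $\rho\le\ell$ are within $O(\rho\lambda)$ hops, because we can follow the tie instead.

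Call a cluster in $L_y$ \emph{raised} if it contains an inner vertex of a bypass of $y$. Set $\tau$ to the parent of $y$ on these clusters, and to $\tau^\circ$ on all others. The root has no bypasses, so this is well defined. Moving related nodes upward keeps them related, so $(T,\tau)$ is a hierarchy of $Q_1$. From now on $U_y$, $S_y$ and $V_y$ refer to it. We have:
\begin{itemize}
\item $U_y$ is the image of $U^\circ_y$ without the raised clusters of $y$, so $|S_y|\le|S^\circ_y|+|L_y|\le\poly$;
\item $V_y$ consists of the unraised clusters in $V^\circ_y$ and the raised clusters of the children of $y$.
\end{itemize}

\begin{lemma}\label{lem:raised}
Suppose a walk in $Q$ of $\mcP^+$-cost $\rho\le\ell/2$ has its inner vertices in $U^\circ_y$, and each end lies in $S^\circ_y$ or in a raised cluster of $y$. Then its ends are within $O((\rho+\lambda)\lambda)$ hops in $Q_1$.
\end{lemma}

\begin{proof}
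If an end lies in a raised cluster, extend the walk inside that cluster to a bypass, and then along the bypass to $S^\circ_y$. This adds $O(\lambda)$ to the cost and moves the end by $O(\lambda)$ hops in $Q_1$. The result is a $y$-walk of cost $\rho+O(\lambda)\le\ell$, and the bound for $y$-walks applies.
\end{proof}

\subsection{Contracting Inside Each Node}

Let $F_y=Q_1[V_y]$, with the system inherited from $\mcP^*$. These graphs are vertex-disjoint.

\begin{lemma}\label{lem:node}
$F_y$ has a clustering with clusters of diameter $\tO(1)$ within $F_y$, such that every piece of $F_y$ whose ends are clusters in $V^\circ_y$ has its ends within $\tO(\kappa)$ hops in the quotient.
\end{lemma}

\begin{proof}
In case (a), the set $V^\circ_y$ is covered by $\poly$ bags of size at most $k$. So there are $\poly$ possible pairs of ends. Apply Lemma~\ref{lem:few} to one piece for each pair that occurs.

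Now consider case (b). Let $Y$ consist of the clusters of $F_y$ that lie in $L_y$, and of those that are an apex of a node marked for $y$ or lie in the adhesion set between such a node and its parent. Then $|Y|\le\poly$.

We claim that $F_y-Y$ has layered treewidth $k'\le\poly$. A vertex of $V^\circ_y$ that survives in $F_y-Y$ is a singleton cluster. It occurs in exactly one marked bag, which is its topmost bag. Two such vertices with different marked bags are nonadjacent, since otherwise the lower of the two bags would contain both. So these vertices induce a subgraph of a disjoint union of torsos with their apices deleted.

The rest of $F_y-Y$ consists of one group of $\poly$ raised clusters for each child $y'$. There are no edges between different groups. The other neighbors of a group lie in the adhesion sets of the boundary edges of $T_{y'}$. The adhesion set of the downward edge has been deleted, so these neighbors lie in a single clique of one torso. Put the group in a layer meeting this clique, or anywhere if it has no neighbors. Add a leaf bag containing the group and the clique. This proves the claim.

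Split the layers of $F_y-Y$ into \emph{bands} of $\beta$ consecutive layers. Any two consecutive bands induce a graph of treewidth less than $2k'\beta$. For this treewidth, Theorem~\ref{thm:core}(a) gives clusters of diameter at most $D_\beta=(\log(8k'\beta\ell))^{O(1)}$. Choose $\beta\le\poly$ with $\beta>(D_\beta+2)\ell$.

Apply Theorem~\ref{thm:core}(a) to each band. For two consecutive bands, let their \emph{seam} be the set of new clusters that meet the last $\ell$ layers of the first band or the first $\ell$ layers of the second. The layers met by one cluster differ by at most $D_\beta\ell$, so different seams are disjoint. Each seam induces a minor of two bands, so we may apply Theorem~\ref{thm:core}(a) to each seam. A piece of $F_y-Y$ either lies in a band or has its image in a seam. In both cases its ends are now within $\tO(\kappa)$ hops.

Lastly, in the current quotient of $F_y$, apply Lemma~\ref{lem:few} to one piece for each pair of vertices of $Y$ joined by a piece. A piece meeting $Y$ consists of a part avoiding $Y$, a part with both ends in $Y$, and another part avoiding $Y$, joined by two edges; the outer parts may be empty. So its ends are also within $\tO(\kappa)$ hops. We have composed three clusterings of diameter $\tO(1)$, which gives diameter $\tO(1)$.
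\end{proof}

\subsection{The Final Hierarchy}

\begin{proof}[Proof of Lemma~\ref{lem:build}]
Apply Lemma~\ref{lem:node} to every $F_y$, and let $\Pi$ be the resulting clustering of $Q$. Each cluster lies in the preimage of a single $V_y$, and has $\mcP^+$-diameter at most $D=\tO(1)$ within that preimage. Its $\mcP$-diameter is thus at most $4D$. The map $\tau$ passes to $Q/\Pi$, and the width remains $\poly$.

\emph{The hierarchy is linked.} Consider a walk in $Q/\Pi$ of cost at most $\rho$ with inner vertices in $U_y$ and ends outside $U_y$. We may assume it has an inner vertex. Lift its pieces to $Q$, trimming the first and last lifts so that only the two ends lie outside the preimage of $U_y$. Consecutive lifts end and start in a common cluster of some $V_x$ with $x\preceq y$. Join them within the preimage of $V_x$.

The resulting walk has $\mcP^+$-cost at most $\rho(D+1)$ and inner vertices in $U^\circ_y$. Each end lies in $S^\circ_y$ or in a raised cluster of $y$. Let $H$ be a sufficiently large constant times $(D+\lambda)\lambda$. If $1\le\rho\le\ell/H$, then Lemma~\ref{lem:raised} applies and puts the ends within $\rho H$ hops.

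\emph{The halves climb.} Each vertex of $P^*$ is an anchor or lies on a bypass between anchors. So it is within $O(\lambda)$ hops of $P$.

We next show that each block $B_i$ has hop diameter $\tO(\kappa)$ in $Q/\Pi$. Call an anchor raised if its cluster in $Q_1$ is raised. Consecutive anchors are within $O(\lambda)$ hops. Any two raised anchors of $B_i$ are within $O(\lambda^2)$ hops, by Lemma~\ref{lem:raised}. A subwalk between anchors of $B_i$ that contains no raised anchor maps to a piece of $F_{y_i}$, so Lemma~\ref{lem:node} puts its ends within $\tO(\kappa)$ hops. For two arbitrary anchors, split the subwalk between them at its first and last raised anchors and combine these three bounds. The remaining vertices of the block are within $O(\lambda)$ hops of an anchor.

On $B_i$, the map $\tau$ equals $y_i$ or the parent of $y_i$. Both are $\preceq y_{i+1}\prec y_{i+2}$ when those nodes exist. So if a record lies in $B_i$, the next record, or else the end of the half, comes no later than the first vertex of $B_{i+2}$. Hence each half is $\tO(\kappa)$-climbing.
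\end{proof}

\section{Contractions via Linked Hierarchies}\label{sec:use}

We now shorten climbing pieces, and then prove Theorem~\ref{thm:core}. In the next lemma, $C_0$ is a sufficiently large constant.

\begin{lemma}\label{lem:climb}
Let $(Q,\mcP)$ be an $\ell$-system with an $H$-linked hierarchy of width at most $k$. Let $b,A,\sigma,\zeta$ be positive integers with
\[
A\ge\sigma,\qquad C_0\,bH\log^2(2k)\le\sigma\le\frac{\ell}{22H},
\]
and put $\eta=23\sigma H+2\zeta$. Let $\mcW$ be the system of all walks with at most $A$ edges and $\mcP$-cost at most $\sigma$. Call a piece \emph{small} if it is covered by $b$ $\mcW$-balls of radius $1$.

There is a clustering with clusters of $\mcP$-diameter $O(\log 2k)$ such that every small $\zeta$-climbing piece $P$ has a suffix with these properties:
\begin{enumerate}
\item its first vertex is within $\eta$ hops of the first vertex of $P$ in the quotient;
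\item all its vertices are within $\eta$ hops of the union of two walks of $Q$, each with at most $20A$ edges.
\end{enumerate}
\end{lemma}

Take checkpoints $c$ from Lemma~\ref{lem:checkpoint} for the system $\mcW$. Let $m=O(\log 2k)$ bound their number on a $\mcW$-ball of radius $2$. Call the walk supplied by that lemma for $v$ the \emph{route} of $v$. It has at most $20A$ edges and $\mcP$-cost at most $20\sigma$. In the rest of the proof, cost means $\mcP$-cost.

\begin{definition}[Request]
A request consists of a small piece $R$ and a node $y$ such that $R$ starts in $U_y$, has an exit $z$ from $U_y$, and ends at its exit from $U_{c(z)}$. We call $z$ its \emph{pivot}, $c(z)$ its \emph{checkpoint}, and the part of $R$ strictly before $z$ its \emph{body}.
\end{definition}

The clustering is built as follows.
\begin{enumerate}
\item For each node $x$, form a graph on $S_x$ by joining the last vertices of any two intersecting requests with checkpoint $x$. Color it by Lemma~\ref{lem:color}, using at most $m'=O(\log 2k)$ colors.
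\item Group the requests into \emph{batches} by their checkpoint and the color of their last vertex. Order the batches by increasing depth of the checkpoint, breaking ties arbitrarily.
\item Process the batches in order. Each request \emph{claims} the longest prefix of its body that avoids all vertices claimed in earlier batches. Merge intersecting claims of the batch into clusters.
\item Make every unclaimed vertex a singleton.
\end{enumerate}

The requests that form one cluster end in one monochromatic component. The ends of each edge of that component are at $\mcP$-distance at most $2$. So clusters have $\mcP$-diameter $O(\log 2k)$.

The next lemma says that chains of blockings can be cut short.

\begin{lemma}\label{lem:chain}
Let $v$ be the first vertex of a request with checkpoint $x$. There is a walk from $v$ to a vertex $z$ with $c(z)\succeq x$ that has cost at most $\sigma$ and whose image has at most $\sigma$ edges.
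\end{lemma}

\begin{proof}
Let $M=bmm'+1$. By the choice of $C_0$, we have $3MH\le\sigma$.

The vertex $v_1=v$ is claimed by some request $R_1$, in a batch no later than that of the given request. Suppose $v_i$ is claimed by a request $R_i$, with node $y_i$ and pivot $z_i$. Follow $R_i$ from $v_i$ to the first vertex after its claim, and call that vertex $v_{i+1}$. If it is the pivot, stop. Otherwise it is claimed by a request $R_{i+1}$ in a strictly earlier batch, and we continue. Each such \emph{leg} has cost at most $1$, and its image has at most one edge.

The bodies of $R_i$ and $R_{i+1}$ intersect, so their checkpoints are related. The same holds for the given request and $R_1$. By the order of the batches, $x\preceq c(z_1)\preceq c(z_2)\preceq\cdots$. It therefore suffices to reach any $z_i$. If we stop within $M$ legs, we are done. Otherwise let $W$ be the concatenation of the first $M$ legs.

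Suppose $W\not\subseteq U_{y_i}$ for some $i\le M$. Starting at $v_i\in U_{y_i}$, follow $W$ forward or backward to an exit $q$ from $U_{y_i}$. Following $R_i$ from $v_i$ gives the exit $z_i$. By Lemma~\ref{lem:exit}, some walk with at most $(M+1)H$ edges joins $q$ to $z_i$. Follow $W$ from $v$ to $q$, and then follow this walk. Both the cost and the number of edges in the image are at most $M+(M+1)H\le\sigma$, as required.

It remains to rule out that $W\subseteq U_{y_i}$ for all $i\le M$. In that case all these $y_i$ lie on the root path of $\tau(v)$. Let $y_j$ be the highest. For each $i\le M$, walk from $v_i$ along $W$ to $v_j$, and then along $R_j$ to $z_j$. This walk leaves $U_{y_i}\subseteq U_{y_j}$, and its exit lies on $R_j$. By Lemma~\ref{lem:exit}, $z_i$ is within $(M+2)H\le\sigma$ hops of $R_j$.

Every walk with at most $\sigma$ edges belongs to $\mcW$, and $R_j$ is small. So $z_1,\dots,z_M$ are covered by $b$ $\mcW$-balls of radius $2$, and have at most $bm$ checkpoints. Then $R_1,\dots,R_M$ lie in at most $bmm'<M$ batches. This is impossible, because their batches are distinct.
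\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:climb}]
Let $p_0,\dots,p_t$ be the records of $P$. We will find an index $s$ and at most two routes such that $p_s$ is within $23\sigma H$ hops of $p_0$ in the quotient, and each record after $p_s$ is within $22\sigma H$ hops of a route. The record $p_s$ will be within $22\sigma H+\zeta$ hops of a route. Since $P$ is $\zeta$-climbing, the suffix from $p_s$ then has both properties.

Let $g$ be the largest index such that $P$ leaves $U_{c(p_g)}$, or $g=-1$ if there is none. Since $P\subseteq U_{\tau(p_t)}$, we have $g<t$. By maximality, $c(p_{g+1})\succeq\tau(p_t)$. So the route of $p_{g+1}$ leaves $U_{\tau(p_i)}$ for every $g+1\le i<t$. Apply Lemma~\ref{lem:exit} to this route and the part of $P$ from $p_{g+1}$. It shows that $p_{g+1},\dots,p_t$ are within $(20\sigma+1)H\le22\sigma H$ hops of the route. If $g\le0$, we may take $s=0$.

Suppose $g\ge1$. The prefix of $P$ up to its exit from $U_{c(p_g)}$, with the node $\tau(p_{g-1})$, is a request with pivot $p_g$. Lemma~\ref{lem:chain} gives a walk $W_0$ from $p_0$ to a vertex $z$ with $c(z)\succeq c(p_g)\succeq\tau(p_g)$. Let $W_1$ be $W_0$ followed by the route of $z$. It has cost at most $21\sigma$, and it leaves $U_{\tau(p_{i-1})}$ for each $1\le i\le g$. Let $e_i$ be that exit. By Lemma~\ref{lem:exit}, $e_i$ is within $22\sigma H$ hops of $p_i$.

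The exits $e_1,\dots,e_g$ occur in this order along $W_1$. Let $s$ be the last index whose exit occurs during $W_0$, or $s=0$ if there is none. In the quotient, $p_s$ is within $\sigma+22\sigma H$ hops of $p_0$. The records $p_{s+1},\dots,p_g$ are within $22\sigma H$ hops of the route of $z$, and the later records were handled above. Finally, $s\le g<t$, and $p_s$ is within $\zeta$ hops of $p_{s+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
A \emph{round} applies Lemma~\ref{lem:build}, and then applies Lemma~\ref{lem:climb} to $Q/\Pi$ with the image of $\mcP^*$. In the second step the width is $\poly$, $H=\tO(1)$ and $\zeta=\tO(\kappa)$. The output of the round is the final quotient with the image of $\mcP^*$. This is again an $\ell$-system satisfying the same hypothesis, (a) or (b).

We perform two rounds. By composition, the final clusters have $\mcP$-diameter $\tO(1)$. In both rounds we take $\sigma=\tO(\kappa)$, so the condition $\sigma\le\ell/(22H)$ follows from $\ell\ge\lambda^{C'}$. The parameters will not depend on the piece. Fix $P\in\mcP$.

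\emph{First round.} Take $b=\kappa$, the least permitted $\sigma$, and $A=\kappa^2+\sigma$. Every piece has at most $\kappa^3$ edges and so is small. Apply Lemma~\ref{lem:climb} to both halves of $P^*$. The images of the two suffixes together form a piece $P'$ of the output system, whose ends are within $\tO(\kappa)$ hops of the ends of $P$. Moreover, $P'$ lies within $\tO(\kappa)$ hops of four walks with at most $20(\kappa^2+\sigma)$ edges each. Cut each of these into $20\kappa$ subwalks with at most $\kappa+\sigma$ edges. This shows that $P'$ is covered by $80\kappa$ balls of hop radius $\tO(\kappa)$.

\emph{Second round.} The rerouted piece $(P')^*$ is within $\tO(1)$ hops of $P'$. So it too is covered by $b=80\kappa$ balls of hop radius $\tO(\kappa)$. Take $A=\sigma=\tO(\kappa)$, at least this radius and large enough for Lemma~\ref{lem:climb}. Then both halves of $(P')^*$ are small. As before, we obtain a walk $P''$ whose ends are within $\tO(\kappa)$ hops of the ends of $P'$. It lies within $\tO(\kappa)$ hops of four walks, and these now have only $\tO(\kappa)$ edges.

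Thus $P''$ is covered by four sets of hop diameter $\tO(\kappa)$. Since it is a walk, its ends are within $\tO(\kappa)$ hops. Hence so are the ends of $P$.
\end{proof}

This proves Theorem~\ref{thm:shortcut} and the distortion bound in Theorem~\ref{thm:spr}. Appendix~\ref{app:time} checks the running time.

\section{Future Work}

The main question left open is the exponent.
\begin{enumerate}
\item Does every $K_h$-minor-free graph admit an $O(\sqrt{\log h})$-SPR solution?
\end{enumerate}
We neither prove nor refute this. Our construction composes several clusterings, each of which costs a logarithmic factor, and the bootstrapping raises their product to a constant power. Even distortion $O(\log h)$ seems to require paying for ball carving only once. It would also be useful to avoid the graph minor structure theorem. Our proof does not need it for graphs of bounded treewidth.

\appendix

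\section{SPR Solutions from Shortcut Clusterings}\label{app:reduction}

As in \cite{Fil20,CCL}, the size of a cluster should be proportional to its distance from the terminals. We arrange this with a single reweighting, a discrete form of the quasihyperbolic metric \cite{GP}.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume that $G$ is connected and has a terminal. Let $\phi(v)=d_G(v,V')$. Give each edge $uv$ of $G-V'$ the weight $w(uv)/\min\{\phi(u),\phi(v)\}$, and let $d^\circ$ be the resulting distance. Along an edge of new weight $t$, the value of $\phi$ changes by a factor of at most $1+t\le e^t$. Hence
\begin{equation}\label{eq:local}
d^\circ(u,v)\le2\quad\Longrightarrow\quad \phi(v)\le e^2\phi(u)\ \text{ and }\ d_G(u,v)\le2e^2\phi(u).
\end{equation}

Take an $(\alpha,1)$-shortcut clustering for $d^\circ$, and add the terminals as singletons. Choose a vertex $r_X$ in each cluster $X$. In the quotient of $G$, give an edge $XX'$ the length
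\[
\omega(XX')=d_G(r_X,r_{X'})+\phi(r_X)+\phi(r_{X'}).
\]
By \eqref{eq:local}, the image of an edge $uv$ has length $O(w(uv)+\phi(u))$. We claim that for all $u,v\in V$,
\begin{equation}\label{eq:omega}
d_\omega([u],[v])\le O(\alpha)\,\bigl(d_G(u,v)+\phi(u)\bigr).
\end{equation}

Follow a shortest path from $u$ to $v$. From the current vertex $x$, let $x'$ be the last vertex with $d_G(x,x')\le\phi(x)/2$. If $x$ is a terminal, then $x'=x$. Otherwise $\phi\ge\phi(x)/2$ between $x$ and $x'$, so $d^\circ(x,x')\le1$. The shortcut property and \eqref{eq:local} then join $[x]$ to $[x']$ by at most $\alpha$ edges of length $O(\phi(x))$. If $x'\ne v$, continue along one more edge of the path to a vertex $x''$. Since $d_G(x,x'')>\phi(x)/2$, this whole step has length $O(\alpha)\,d_G(x,x'')$. A final step with $x'=v$ has length $O(\alpha\phi(x))$, and $\phi(x)\le\phi(u)+d_G(u,v)$. Summing over the steps proves \eqref{eq:omega}.

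Now take a shortest-path forest for $\omega$ rooted at the terminals, and let $t(X)$ be the root of the tree containing $X$. Contract each tree to its root, and give each edge $tt'$ of the result the weight $d_G(t,t')$. This is a minor $G'$ on $V'$ with $d_{G'}\ge d_G$.

The length $\omega$ dominates the $G$-distance between representatives. Applying \eqref{eq:omega} to $r_X$ and its nearest terminal therefore gives $d_G(r_X,t(X))\le O(\alpha)\,\phi(r_X)$. So every edge $XX'$ satisfies $d_G(t(X),t(X'))\le O(\alpha)\,\omega(XX')$. For terminals $u$ and $v$, we conclude that
\[
d_{G'}(u,v)\le O(\alpha)\,d_\omega([u],[v])\le O(\alpha^2)\,d_G(u,v).\qedhere
\]
\end{proof}

\section{Running Time}\label{app:time}

Let $n=|V|$. Theorem~\ref{thm:reduction} uses one shortcut clustering. The proof of Theorem~\ref{thm:shortcut} obtains it from $O(\log n)$ applications of Theorem~\ref{thm:core}, at scales that can be computed in advance. Each application starts from a system generated by at most $n^2$ walks, with $\ell\le n$.

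Within an application there are two rounds, and the calls from case (b) to case (a) are nested only once. Every system except $\mcP^+$ and $\mcW$ therefore has polynomial size and can be listed, as can the requests. Whether two vertices are joined by a piece of $\mcP^+$ through a given set can be tested by breadth-first search in each $\mcP$-ball of radius $2$. Ties are then found by a shortest-path computation. Whether two vertices are joined by a walk of $\mcW$ can be tested by dynamic programming over the numbers of edges and pieces.

For fixed $h$, the decomposition of \cite{GSW} is computable in deterministic polynomial time. The layered decompositions of \cite{DMW} are built from its embeddings by breadth-first search. They supply the tree decompositions needed in case (a), and these pass to quotients. All remaining steps are the explicit greedy procedures described above.

\end{document}
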